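\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\size}{size}
\newcommand{\ZZ}{\mathbb{Z}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Examples}[Theorem]{Examples}

\begin{document}

\title{Odd Exchange Relations of Discrete Polymatroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give explicit generators for the toric ideal of an arbitrary discrete
polymatroid. They are the quadrics together with one family of cubics,
each arising from a single cyclic exchange of odd length. Whether these
cubics can be omitted, as the quadratic form of White's conjecture
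predicts, is not decided.
\end{abstract}

\section*{Introduction}

The ways in which bases can trade their elements are recorded by a toric
ideal. Write $\varepsilon_1,\ldots,\varepsilon_n$ for the unit vectors of
$\ZZ^n$. For $u\in\ZZ_+^n$ and $T\subset[n]=\{1,\ldots,n\}$, put
$u(T)=\sum_{i\in T}u(i)$ and $|u|=u([n])$. Following Herzog and Hibi
\cite{HH}, we call a nonempty finite set $P\subset\ZZ_+^n$ a
\emph{discrete polymatroid} if
\begin{enumerate}
\item[(D1)] $P$ contains, with $u$, all $v\in\ZZ_+^n$ with $v\leq u$;
\item[(D2)] for $u,v\in P$ with $|u|<|v|$ one has $u+\varepsilon_i\in P$
for some $i$ with $u(i)<v(i)$.
\end{enumerate}
Its maximal vectors are its \emph{bases}, and its \emph{ground set rank
function} is $\rho(T)=\max\{u(T):u\in P\}$. Matroids are the case of
$(0,1)$-vectors. Let $B$ be the set of bases and $K$ a field. The
\emph{base ring} is $K[B]=K[t^us:u\in B]$, and the \emph{toric ideal}
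$I_B\subset K[x_u:u\in B]$ is the kernel of the map $x_u\mapsto t^us$.

White \cite{White} conjectured for matroids, and Herzog and Hibi for
discrete polymatroids, that $I_B$ is generated by symmetric exchange
relations. The latter authors also asked whether $I_B$ has a quadratic
Gr\"obner basis and whether $K[B]$ is Koszul. The conjecture was disproved
by Larson \cite{Larson}, and the Fano matroid has no quadratic Gr\"obner
basis \cite{BCLLM,DFMR}. Two problems remain:
\begin{enumerate}
\item[(a)] Is $I_B$ generated by quadrics?
\item[(b)] Is $K[B]$ Koszul?
\end{enumerate}
The answer to (a) is known to be affirmative for graphic matroids
\cite{Blasiak}, for strongly base orderable matroids \cite{LM}, and for
regular and split matroids \cite{Ercan}. The answer to (b) is affirmative
for transversal polymatroids \cite{Conca}. For an arbitrary matroid,
Laso\'n and Micha{\l}ek \cite{LM} proved White's conjecture up to
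saturation. Laso\'n \cite{Lason} bounded the degrees of the generators in
terms of the rank, and Ercan \cite{Ercan} lowered the bound to
$\max\{2,d\}$, where $d$ is the smaller of rank and corank.

The present paper falls short of solving (a) or (b). What it does is to
exhibit, for every discrete polymatroid, a family of relations which must
contain a counterexample to (a) if there is one.

Let $m\geq1$, $l\geq0$ and $N=2m+2l+1$, and consider the word
\[
(c_1,\ldots,c_N)=(\underbrace{1,2,\ldots,1,2}_{2m},\,3,\,
\underbrace{1,3,\ldots,1,3}_{2l}).
\]
Let $u_1,u_2,u_3\in B$ and $i_1,\ldots,i_N\in[n]$, and put $i_{N+1}=i_1$.
Suppose that each vector $u_{c_j}+\varepsilon_{i_j}-\varepsilon_{i_{j+1}}$
is a base, and that so are the three vectors
\[
v_c=u_c+\sum_{j:\,c_j=c}(\varepsilon_{i_j}-\varepsilon_{i_{j+1}}),
\qquad c=1,2,3.
\]
Then $x_{u_1}x_{u_2}x_{u_3}-x_{v_1}x_{v_2}x_{v_3}$ belongs to $I_B$, and we
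call it an \emph{odd exchange relation}. In this exchange one unit passes
from $u_2$ to $u_3$, none passes from $u_3$ to $u_2$, and all other units
pass to or from $u_1$. We call the relation \emph{degenerate} if
\[
u_1(T)=u_2(T)=\rho(T)>u_3(T)\quad\text{for some } T\subset[n].
\]
In particular, $u_1$ and $u_2$ then lie on a face of the base polytope
which does not contain $u_3$. Our main result is

\medskip
\noindent{\bf Theorem 5.1.} {\em The toric ideal of a discrete polymatroid
is generated by quadratic binomials and degenerate odd exchange
relations.}
\medskip

Thus no generator of degree greater than three is needed. The point of the
theorem, however, is the shape of the cubics. It is deduced from a
statement on ordered partitions of a matroid.

\medskip
\noindent{\bf Theorem 4.6.} {\em Any two partitions of a matroid into $k$
bases are connected by quadratic moves and degenerate odd moves.}
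\medskip

Section 1 recalls the exchange theorems which we use. In Section 2 we show
that, by Greene's theorem \cite{Greene}, an exchange can be handed over
from one base to another. Section 3 treats the case in which one base
changes by a single element. The function $\eta$ used there is modeled on
the one which occurs in the theory of amalgams \cite[Section 11.4]{Oxley}.
In Section 4 these tools are applied to a closest pair of partitions which
are not connected. The argument with cycles of negative cost comes from
weighted matroid intersection \cite[Chapter 41]{Schrijver}, and the plan of
steering two partitions towards a common base goes back to \cite{Blasiak}
and \cite{Lason}. Section 5 returns to polymatroids.

\section{Partitions into bases}

Throughout Sections 1--4, $M$ is a matroid of rank $r$ on a set $E$ with
$|E|=kr$. Its rank function is $\rk$ and its closure operator is $\cl$. We
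abbreviate $A\cup\{a\}$ and $A\setminus\{a\}$ to $A+a$ and $A-a$.

For a base $A$ and $X\subset E$, let $A[X]$ be the smallest subset of $A$
whose closure contains $X$. It is the union of the sets $A[a]=A[\{a\}]$
with $a\in X$. For $a\notin A$ and $b\in A$, the following are equivalent:
$b\in A[a]$; $a\notin\cl(A-b)$; $A-b+a$ is a base.

\begin{Proposition}\label{known}
Let $A$ and $A'$ be bases of $M$.
\begin{enumerate}
\item[(a)] {\em (Brualdi \cite{Brualdi})} There is a bijection
$\beta\colon A'\setminus A\to A\setminus A'$ with $\beta(a)\in A[a]$ for
all $a$.
\item[(b)] {\em (Greene \cite{Greene})} If $A\cap A'=\emptyset$ and
$X\subset A$, then there is $D\subset A'$ such that $(A\setminus X)\cup D$
and $(A'\setminus D)\cup X$ are bases.
\item[(c)] {\em (\cite[Theorem 39.13]{Schrijver})} Let
$a_1,\ldots,a_s\notin A$ and $b_1,\ldots,b_s\in A$ be distinct, with
$b_i\in A[a_i]$ for all $i$ and $b_j\notin A[a_i]$ for $i<j$. Then
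$(A\setminus\{b_1,\ldots,b_s\})\cup\{a_1,\ldots,a_s\}$ is a base.
\end{enumerate}
\end{Proposition}

\begin{Proposition}[Edmonds \cite{Edmonds}]\label{intersection}
The intersection of the base polytopes of two matroids on the same set is
the convex hull of the indicator vectors of their common bases.
\end{Proposition}

A \emph{partition} is a sequence $\pi=(B_1,\ldots,B_k)$ of disjoint bases
of $M$, called its \emph{classes}. The classes of $\pi'$ are written
$B'_c$. The \emph{exchange graph} $G(\pi)$ is the directed graph on $E$
with an arc $a\to b$ whenever $a\notin B_c$ and $b\in B_c[a]$ for some $c$.
This arc has \emph{tail} $a$, \emph{head} $b$ and \emph{label} $c$, and we
also call it a $c$-arc. Consecutive arcs of a walk have different labels.

Let $\gamma$ be a directed cycle of $G(\pi)$. We say that partitions $\pi$
and $\pi'$ \emph{differ along} $\gamma$ if, for all $c$, the set
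$B_c\setminus B'_c$ consists of the heads, and $B'_c\setminus B_c$ of the
tails, of the $c$-arcs of $\gamma$. Equivalently, a vertex of $\gamma$ lies
in the class of $\pi$ given by the label of its incoming arc and in the
class of $\pi'$ given by the label of its outgoing arc, while every other
element has the same class in $\pi$ and $\pi'$.

\begin{Definition}
Two partitions are related by a \emph{quadratic move} if they agree outside
two classes. They are related by an \emph{odd move} if they differ along a
cycle whose labels, read from a suitable arc, form the word
\[
(p,q)^m,\;s,\;(p,s)^l
\]
with distinct $p,q,s$, with $m\geq1$ and with $l\geq0$. The odd move is
\emph{degenerate} if there is a flat $F$ of $M$ with
\[
|B_p\cap F|=|B_q\cap F|=\rk F>|B_s\cap F|.
\]
We write $\pi\sim\pi'$ for the equivalence relation generated by quadratic
moves and degenerate odd moves.
\end{Definition}

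\section{Changing the labels of a cycle}

In this section $\pi$ and $\pi'$ differ along $\gamma$, and $c\neq c'$ are
two labels. We say that a relabeling of the arcs of $\gamma$ is
\emph{realized} if one quadratic move on $\pi$ and one on $\pi'$ lead to
partitions $\sigma=(C_1,\ldots,C_k)$ and $\sigma'=(C'_1,\ldots,C'_k)$ such
that $\gamma$, with its new labels, is a cycle of $G(\sigma)$ along which
$\sigma$ and $\sigma'$ differ.

\begin{Lemma}\label{interchange}
Let $R\subset E$ satisfy $B_c[R]\cup B_{c'}[R]\subset R$. Suppose that each
arc of $\gamma$ with label $c$ or $c'$ has both or neither of its ends in
$R$. Then the interchange of the labels $c$ and $c'$ on the arcs of
$\gamma$ with both ends in $R$ is realized.
\end{Lemma}

\begin{proof}
Both $B_c\cap R$ and $B_{c'}\cap R$ are bases of $R$. By the assumption on
$\gamma$, the independent sets $B'_c\cap R$ and $B'_{c'}\cap R$ have the
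same cardinality as these, and so they are bases of $R$ as well. Hence
interchanging the classes $c$ and $c'$ inside $R$ transforms $\pi$ and
$\pi'$ into partitions $\sigma$ and $\sigma'$. In these the vertices of
$\gamma$ lie in the classes prescribed by the new labels, and all other
elements have the same class in both.

It remains to see that the arcs survive. Let $a\to b$ be a $c$-arc of
$\gamma$. If $a,b\in R$, then $B_c[a]\subset C_{c'}$, so that $a\to b$ is a
$c'$-arc of $G(\sigma)$. If $a,b\notin R$, then
$\cl(C_c-b)=\cl(B_c-b)$, so that it is still a $c$-arc. The same argument
applies to the $c'$-arcs, and the other classes are unchanged.
\end{proof}

The next lemma does not require the two classes to span a common flat.

\begin{Lemma}\label{transfer}
Let $S$ be a set of $c$-arcs of $\gamma$, and let $X\subset B_c$ contain
$B_c[a]$ for the tail $a$ of each arc in $S$. Put $Y=B_{c'}[X]$ and
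$W=B_c[Y]$. Suppose that
\begin{enumerate}
\item[(i)] $Y$ contains no head of a $c'$-arc of $\gamma$;
\item[(ii)] $W$ contains no head of a $c$-arc of $\gamma$ outside $S$.
\end{enumerate}
Then giving the label $c'$ to all arcs in $S$ is realized.
\end{Lemma}

\begin{proof}
Since $X\subset\cl Y\subset\cl W$, we have $X\subset W$. Let $X'$ arise
from $X$ by replacing the heads of the arcs in $S$ by their tails. By (ii),
both $X'$ and $W'=(W\setminus X)\cup X'$ are subsets of $B'_c$. As
$X'\subset\cl X$ and $|X'|=|X|$, it follows that $\cl X'=\cl X$ and
$\cl W'=\cl W$. By (i) we have $Y\subset B'_{c'}$.

Use Proposition \ref{known}(b) to choose $D\subset B_{c'}$ such that
\[
C_c=(B_c\setminus X)\cup D\quad\text{and}\quad
C_{c'}=(B_{c'}\setminus D)\cup X
\]
are bases. Then $|D|=|X|$. The independent set $(Y\setminus D)\cup X$ lies
in $\cl Y$, which forces $D\subset Y$. Comparing cardinalities, we obtain
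\begin{equation}\label{spans}
\cl\big((Y\setminus D)\cup X\big)=\cl Y,\qquad
\cl\big((W\setminus X)\cup D\big)=\cl W.
\end{equation}
Now set
\[
C'_c=(B'_c\setminus X')\cup D\quad\text{and}\quad
C'_{c'}=(B'_{c'}\setminus D)\cup X'.
\]
The first set arises from $B'_c$ by replacing $W'$ with
$(W\setminus X)\cup D$. The second arises from $B'_{c'}$ by replacing $Y$
with $(Y\setminus D)\cup X'$. By \eqref{spans} both are spanning sets with
$r$ elements, hence bases. Keeping the other classes, we get $\sigma$ and
$\sigma'$.

The set $D$ contains no vertex of $\gamma$. The vertices of $\gamma$ in $X$
are the heads of the arcs in $S$, and those in $X'$ are their tails. So the
classes of all elements are as required.

An arc $a\to b$ in $S$ is a $c'$-arc of $G(\sigma)$, because
$B_c[a]\subset X\subset C_{c'}$. If $b$ is the head of any other $c$-arc of
$\gamma$, then $b\notin W$, and \eqref{spans} gives
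$\cl(C_c-b)=\cl(B_c-b)$. If $b$ is the head of a $c'$-arc of $\gamma$, then
$b\notin Y$, and \eqref{spans} gives $\cl(C_{c'}-b)=\cl(B_{c'}-b)$. Thus
these arcs survive too.
\end{proof}

\section{Single exchanges}

The degeneracy condition in our theorems comes from the following

\begin{Proposition}\label{single}
Let $\pi$ and $\pi'$ agree outside the classes $1,2,3$, and let
$B'_3=B_3-x+z$. Suppose that every flat $F$ with
$|B_1\cap F|=|B_2\cap F|=\rk F$ also satisfies $|B_3\cap F|=\rk F$. Then
$\pi$ and $\pi'$ are connected by quadratic moves.
\end{Proposition}

\begin{proof}
We suppress the classes other than $1,2,3$, and we may assume that
$z\in B_2$. Put $J=B_3+z$ and $U=(B_1\cup B_2)-z$.

For $e\in B_1\cup B_2$, let $h(e)$ be the length of a shortest path from
$e$ to $z$ in $G(\pi)$ with labels in $\{1,2\}$. Let $R\subset U$ be the
set of those $e$ with $h(e)=\infty$. Then $B_1[R]\cup B_2[R]\subset R$, so
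that both $B_1\cap R$ and $B_2\cap R$ are bases of $F=\cl R$. By
hypothesis, $B_3\cap F$ is a base of $F$ as well.

Clearly $z\notin F$. Also $x\notin F$, since $U+x$ is a union of two bases
and $U$ already has $2\rk F$ elements in $F$. Hence, if $C$ is the circuit
of $M$ in $J$, then $C_0=C\setminus F$ is a circuit of $M/F$ containing $x$
and $z$.

Call $a\in C_0$ \emph{good} if $\pi$ is connected by quadratic moves to
some partition with third class $J-a$. It is then connected to all such
partitions. The element $z$ is good, and our task is to show that $x$ is
good. Let $X$ be the set of good elements, and suppose that
$X'=C_0\setminus X$ is not empty.

Fix $e\in B_1\setminus R$ and a shortest path from $e$ to $z$ as above. For
$c=1,2$, let $A_c$ arise from $B_c$ by replacing the heads of the $c$-arcs
of this path by their tails. By Proposition \ref{known}(c), $A_1$ and $A_2$
are bases. Moreover $A_1\cup A_2=U$ and $A_1\cap A_2=\{e\}$. The hyperplane
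$H_e=\cl(A_1-e)$ does not contain $e$, but it contains every other
$f\in B_1$ with $h(f)\geq h(e)$. In particular $F\subset H_e$.

For each $a\in C_0\setminus H_e$ we have the partition
\[
(A_1-e+a,\;A_2,\;J-a),
\]
and any two of these are related by a quadratic move. Consequently $H_e$
contains $X$ or $X'$.

Order $B_1\setminus R=\{e_1,\ldots,e_t\}$ so that
$h(e_1)\geq\cdots\geq h(e_t)$. Here $t=r-\rk F$. Put
$T_j=F\cup\{e_1,\ldots,e_j\}$ and
\[
\eta(T)=\rk(T\cup X)+\rk(T\cup X')-\rk(T\cup X\cup X').
\]
Since $C_0$ is a circuit of $M/F$, we have $\eta(T_0)=\rk F+1$.

We claim that $\eta(T_j)\geq\eta(T_{j-1})+1$. Note that
$T_{j-1}\subset H_{e_j}$, and let, say, $X\subset H_{e_j}$. Then adding
$e_j$ to $T_{j-1}$ raises the first term of $\eta$ by one. By
submodularity, it does not lower the difference of the other two terms.
This proves the claim, and so $\eta(T_t)\geq r+1$. But $T_t$ spans $M$,
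whence $\eta(T_t)=r$, a contradiction.
\end{proof}

\section{The connectedness theorem}

Let $k\geq3$ and $r\geq1$. We call the label $k$ \emph{heavy} and the other
labels \emph{light}, and use the same words for arcs. Put
$\omega_k=\Omega=|E|$ and $\omega_c=1$ for $c<k$, and define
\[
\dis(\pi,\pi')=\sum_{c=1}^k\omega_c\,|B_c\setminus B'_c|.
\]
A pair $(\pi,\pi')$ is \emph{critical} if $\pi\not\sim\pi'$ and
$\dis(\pi,\pi')$ is minimal with this property. In the five lemmata below,
$(\pi,\pi')$ is a critical pair with $B_k\neq B'_k$.

A $c$-arc $a\to b$ of $G(\pi)$ has \emph{size} $\omega_c$ and \emph{cost}
\[
\omega_c\big(\chi_c(b)-\chi_c(a)\big),
\]
where $\chi_c$ is the indicator function of $B'_c$. The size and the cost
of a walk are the sums over its arcs. The cost of an arc never exceeds its
size. It is at most $0$ if $a\in B'_c$ or $b\notin B'_c$.

\begin{Lemma}\label{negative}
A closed walk in $G(\pi)$ of negative cost has size at least
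$\dis(\pi,\pi')$.
\end{Lemma}

\begin{proof}
Consider two matroids on $E\times[k]$. The first is the direct sum of $k$
copies of $M$. The bases of the second contain exactly one element of each
set $\{e\}\times[k]$. Their common bases are the partitions.

Let $y$ be the indicator vector of $\pi$. For a $c$-arc $\alpha$ from $a$
to $b$, let $y_\alpha$ arise from $y$ by replacing $(b,c)$ with $(a,c)$.
This is a base of the first matroid. Let $\bar y$ be the average of the
$y_\alpha$ over the $N$ arcs of the given walk. Then $\bar y$ lies in the
base polytope of the first matroid. Since the walk is closed, it lies in
that of the second as well. By Proposition \ref{intersection}, $\bar y$ is
a convex combination of partitions, with positive coefficients.

The function $\sigma\mapsto\dis(\sigma,\pi')$ is the restriction of the
affine function
\[
y'\mapsto\sum_c\omega_c\sum_{e\in B'_c}\big(1-y'(e,c)\big).
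\]
Its value at $\bar y$ is $\dis(\pi,\pi')$ plus $1/N$ times the cost of the
walk. Hence some partition $\sigma=(C_1,\ldots,C_k)$ in the combination has
$\dis(\sigma,\pi')<\dis(\pi,\pi')$, and so $\sigma\sim\pi'$. It follows
that $\pi\not\sim\sigma$, whence $\dis(\pi,\sigma)\geq\dis(\pi,\pi')$.

On the other hand, each element of $C_c\setminus B_c$ is the tail of a
$c$-arc of the walk. Therefore $\dis(\pi,\sigma)$ is at most the size of
the walk.
\end{proof}

For distinct vertices $x,y$ of a cycle $\gamma$, we write $\gamma[x,y]$ for
the path from $x$ to $y$ along $\gamma$.

\begin{Lemma}\label{shortcut}
The partitions $\pi$ and $\pi'$ differ along a cycle $\gamma$. If $Q$ is a
walk in $G(\pi)$ from $x$ to $y$, where $x\neq y$ are vertices of $\gamma$,
then
\[
\cost Q<\size\gamma[y,x]\quad\text{implies}\quad
\size Q\geq\size\gamma[x,y].
\]
\end{Lemma}

\begin{proof}
Apply Proposition \ref{known}(a) to $B_c$ and $B'_c$ for each $c$. This
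yields a set of arcs in which every element that changes its class is the
tail of one arc and the head of one arc. These arcs form disjoint cycles of
total size $\dis(\pi,\pi')$, and the cost of each arc is minus its size. By
Lemma \ref{negative} there is only one cycle $\gamma$.

For the second assertion, apply Lemma \ref{negative} to $Q$ followed by
$\gamma[y,x]$.
\end{proof}

Since $B_k\neq B'_k$, the cycle $\gamma$ has heavy arcs. Deleting them
leaves paths of positive length, which we call \emph{segments}. Each
segment starts at the head of a heavy arc and ends at the tail of the next
one.

\begin{Lemma}\label{geodesic}
Let $u_0\to u_1\to\cdots\to u_s$ be a segment, and let $L_j$ be the set of
elements which can be reached from $u_0$ by at most $j$ light arcs. Then
the vertices of $\gamma$ in $L_j$ are the $u_i$ with $i\leq j$.
\end{Lemma}

\begin{proof}
Let $v\neq u_0$ be a vertex of $\gamma$ in $L_j$, and let $Q$ be a shortest
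light path from $u_0$ to $v$. It has fewer than $\Omega$ arcs. The path
$\gamma[v,u_0]$ ends with a heavy arc, so that
$\cost Q<\size\gamma[v,u_0]$. Lemma \ref{shortcut} gives
$\size\gamma[u_0,v]\leq\size Q<\Omega$. Hence $\gamma[u_0,v]$ has no heavy
arc and has at most $j$ arcs, that is, $v=u_i$ with $i\leq j$. The converse
is clear.
\end{proof}

A realized relabeling which only changes light labels into light labels
preserves the distance. It therefore produces another critical pair, to
which all the preceding lemmata apply. We use this repeatedly.

\begin{Lemma}\label{two}
After passing to another critical pair, with the same cycle and the same
heavy arcs, we may assume that all light arcs of $\gamma$ have label $1$ or
$2$. Moreover, on each segment separately, we may prescribe which of the
two alternating patterns occurs.
\end{Lemma}

\begin{proof}
Fix a segment $u_0\to\cdots\to u_s$ with labels $c_1,\ldots,c_s$, and keep
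the notation of Lemma \ref{geodesic}. For each light $c$ we have
$B_c[L_j]\subset L_{j+1}$.

Suppose that at least three labels occur on the segment. Choose $i\geq1$
such that $c_1,\ldots,c_{i+1}$ take only two values, while $c_{i+2}$ is a
third one. Put $c=c_i$ and $c'=c_{i+2}$. Let $S$ be the set of $c$-arcs
among the first $i$ arcs of the segment, and let $X=B_c\cap L_i$. We verify
the hypotheses of Lemma \ref{transfer}.

The tails of the arcs in $S$ lie in $L_{i-1}$, so $X$ contains the required
sets. Next, $Y\subset L_{i+1}$, and none of $u_0,\ldots,u_{i+1}$ lies in
$B_{c'}$. By Lemma \ref{geodesic} this gives (i). Finally,
$W\subset L_{i+2}$, and neither $u_{i+1}$ nor $u_{i+2}$ lies in $B_c$. This
gives (ii).

Hence the arcs in $S$ can be given the label $c'$. After this the first
$i+2$ arcs of the segment carry only two labels, and the other segments
keep their labels. Repeating the step, we reach a critical pair for which
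every segment carries at most two labels.

Now let $R=\bigcup_jL_j$. Then $B_c[R]\subset R$ for all light $c$, and by
Lemma \ref{geodesic} the vertices of $\gamma$ in $R$ are those of the
chosen segment. So Lemma \ref{interchange} allows us to interchange any two
light labels on this segment alone. Both assertions follow.
\end{proof}

\begin{Lemma}\label{heavy}
There is no nonempty set $S$ of heavy arcs of $\gamma$ such that
\begin{enumerate}
\item[(a)] every arc of $\gamma$ adjacent to an arc in $S$ has label $1$;
\item[(b)] no segment of length one joins an arc in $S$ and a heavy arc
outside $S$, in either order.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $S$ is such a set. We apply Lemma \ref{transfer} with $c=k$
and $c'=2$, taking for $X$ the union of the sets $B_k[a]$, where $a$ runs
over the tails of the arcs in $S$.

Assume that $Y$ contains the head $b$ of a $2$-arc $\beta$ of $\gamma$.
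Then there are an arc $\alpha\in S$, with tail $a$, and a walk
$Q\colon a\to u\to b$ with labels $k,2$. Since $a\in B'_k$ and
$b\notin B'_2$, we have $\cost Q\leq0$. By (a) the arcs $\alpha$ and
$\beta$ are not adjacent. Hence $a\neq b$, and $\gamma[a,b]$ contains
$\alpha$, $\beta$ and at least one more arc. Thus
\[
\cost Q<\size\gamma[b,a]\quad\text{and}\quad
\size Q=\Omega+1<\size\gamma[a,b],
\]
contrary to Lemma \ref{shortcut}.

Assume that $W$ contains the head $b$ of a heavy arc $\beta\notin S$ of
$\gamma$. Then there are an arc $\alpha\in S$, with tail $a$, and a walk
$Q\colon a\to u\to v\to b$ with labels $k,2,k$. Its first and last arcs
have cost at most $0$, so that $\cost Q\leq1$. By (b), each of the two
parts of $\gamma$ strictly between $\alpha$ and $\beta$ has at least two
arcs. Thus
\[
\cost Q<2\leq\size\gamma[b,a]\quad\text{and}\quad
\size Q=2\Omega+1<\size\gamma[a,b],
\]
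again contrary to Lemma \ref{shortcut}.

Consequently the arcs in $S$ can be given the label $2$. The resulting
partitions $\sigma\sim\pi$ and $\sigma'\sim\pi'$ are inequivalent, and
their distance is smaller by $|S|(\Omega-1)>0$. This is impossible.
\end{proof}

We can now prove the combinatorial form of our main result.

\begin{Theorem}\label{connected}
Any two partitions of a matroid into $k$ bases are connected by quadratic
moves and degenerate odd moves.
\end{Theorem}

\begin{proof}
We use induction on $k$. The cases $k\leq2$ and $r=0$ are trivial. Suppose
that $k\geq3$ and that a critical pair $(\pi,\pi')$ exists.

If $B_k=B'_k$, then the induction hypothesis for the restriction of $M$ to
$E\setminus B_k$ gives $\pi\sim\pi'$. Indeed, a flat which shows that a
move in the restriction is degenerate may be replaced by its closure in
$M$. So $B_k\neq B'_k$, and the preceding lemmata apply.

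By Lemma \ref{two} we may assume that all light labels on $\gamma$ are $1$
or $2$, and that each segment of length one has label $1$. Call the other
segments \emph{long}. We distinguish three cases.

\medskip
\noindent First case: there are at least two long segments. Let $Q$ be one
of them and $Q'$ the next one along $\gamma$, and let $S$ be the set of
heavy arcs between $Q$ and $Q'$. By Lemma \ref{two} we may assume that $Q$
ends, and $Q'$ begins, with the label $1$. Then $S$ contradicts Lemma
\ref{heavy}.

\medskip
\noindent Second case: all segments have odd length. We may assume that
each of them begins and ends with the label $1$. Then the set of all heavy
arcs contradicts Lemma \ref{heavy}.

\medskip
\noindent Third case: there is exactly one long segment, and its length
$2m$ is even. We may assume that it begins with the label $1$. The labels
of $\gamma$ then form the word
\[
(1,2)^m,\;k,\;(1,k)^l,
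\]
so that $\pi$ and $\pi'$ are related by an odd move. It suffices to show
that this move is degenerate, for then $\pi\sim\pi'$.

Let $l=0$. Then $B_k$ and $B'_k$ differ by a single exchange. If the move
were not degenerate, then Proposition \ref{single}, with $k$ in place of
$3$, would give $\pi\sim\pi'$.

Let $l\geq1$. Let $R$ be the set of elements which can be reached by light
arcs from the start of the long segment, and put $F=\cl R$. For each light
$c$ the set $B_c\cap R$ is a base of $F$. Let $a\to b$ be the heavy arc
which follows the long segment. Then $a\in F$, and $b$ is the start of
another segment, say $b\to b'$.

If $b$ were in $F$, then $b'\in B_1[b]\subset R$, contrary to Lemma
\ref{geodesic}. Hence $b\in B_k[a]\setminus F$. This shows that
$B_k\cap F$ does not span $F$, and the move is degenerate.
\end{proof}

\section{The toric ideal of a discrete polymatroid}

To pass from matroids to polymatroids we split each coordinate into copies,
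as in Helgason \cite{Helgason}. We shall need the formula
\begin{equation}\label{rank}
\max\{|u|:u\in P,\ u\leq y\}
=\min_{T\subset[n]}\big(\rho(T)+y([n]\setminus T)\big),
\qquad y\in\ZZ_+^n.
\end{equation}
It is due to Edmonds \cite{Edmonds} for integral polymatroids, and it
applies to discrete polymatroids by \cite[Theorem 3.4]{HH}.

\begin{Theorem}\label{main}
The toric ideal of a discrete polymatroid is generated by quadratic
binomials and degenerate odd exchange relations.
\end{Theorem}

\begin{proof}
Let $J\subset I_B$ be the ideal which these binomials generate. As a vector
space, $I_B$ is spanned by the binomials
$x_{u_1}\cdots x_{u_k}-x_{v_1}\cdots x_{v_k}$ with
$\sum u_c=\sum v_c$. Fix one of them, and let $w$ be the common sum.

Let $E$ be the disjoint union of sets $E_1,\ldots,E_n$ with $|E_i|=w(i)$.
For $A\subset E$ put
\[
\bar A=(|A\cap E_1|,\ldots,|A\cap E_n|).
\]
By (D1) and (D2), the sets $A$ with $\bar A\in P$ are the independent sets
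of a matroid $M$. Since $u_1\leq w$, its bases are the sets $A$ with
$\bar A\in B$. Distributing the elements of each $E_i$, we find partitions
$\pi$ and $\pi'$ of $M$ with $\bar B_c=u_c$ and $\bar B'_c=v_c$ for all
$c$.

To each partition associate the monomial $\prod_cx_{\bar B_c}$. By Theorem
\ref{connected}, it is enough to show that a move changes this monomial by
an element of $J$. For a quadratic move this is clear. An odd move changes
it by a multiple of an odd exchange relation, in which $i_j$ is the index
of the set $E_i$ containing the tail of the $j$th arc.

It remains to see that this relation is degenerate if the move is. Let $F$
be a flat with
\[
|B_p\cap F|=|B_q\cap F|=\rk F>|B_s\cap F|.
\]
Write $E_T=\bigcup_{i\in T}E_i$. By \eqref{rank} there is $T\subset[n]$
with $\rk F=\rho(T)+|F\setminus E_T|$. Since $B_p$ and $B_q$ are disjoint,
and each has at most $\rho(T)$ elements in $E_T$, we get
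\[
2\rk F\leq2\rho(T)+|F\setminus E_T|.
\]
Hence $F\subset E_T$ and $\rk F=\rho(T)\geq\rk E_T$. As $F$ is a flat, it
follows that $F=E_T$. Therefore
$\bar B_p(T)=\bar B_q(T)=\rho(T)>\bar B_s(T)$, as required.
\end{proof}

\begin{Corollary}\label{criterion}
For a discrete polymatroid with set of bases $B$, the following conditions
are equivalent:
\begin{enumerate}
\item[(a)] $I_B$ is generated by quadrics;
\item[(b)] every degenerate odd exchange relation lies in the ideal
generated by the quadrics of $I_B$.
\end{enumerate}
\end{Corollary}

\begin{Examples}
(a) For $m=1$ and $l=0$ the odd exchange relation reads
\[
x_{a+\varepsilon_i}\,x_{b+\varepsilon_j}\,x_{c+\varepsilon_h}
-x_{a+\varepsilon_h}\,x_{b+\varepsilon_i}\,x_{c+\varepsilon_j}.
\]
Here three bases pass one unit each around a triangle. Proposition
\ref{single} shows that such a relation is a consequence of the quadrics
unless it is degenerate.

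(b) Consider the three polymatroids with sets of bases
$\{\varepsilon_1,\varepsilon_2\}$, $\{\varepsilon_2,\varepsilon_3\}$ and
$\{\varepsilon_3,\varepsilon_1\}$. The vector $(1,1,1)$ is a sum of one
base of each in exactly two ways. These two sums differ by a triangle as in
(a), and no quadratic move applies to either. Thus a proof of condition (b)
in Corollary \ref{criterion} has to use that the three bases belong to the
same polymatroid.
\end{Examples}

Lemma \ref{transfer} does use this, but it cannot make two adjacent arcs
share a label, and so it leaves a cycle of odd length with three labels.
We do not know whether the relations which remain are always consequences
of the quadrics.

\end{document}
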